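\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\sn}{\par\smallskip\noindent}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\KK}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Sh}{^{\rm Sh}}
\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[NIP fields, Kummer extensions and largeness]{NIP fields with finitely many Kummer extensions, and the reduction of Shelah's conjecture to largeness}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Shelah's conjecture on NIP fields for all fields with small absolute Galois group, in every characteristic and with no assumption on the dp-rank. It suffices that every finite extension has finitely many Kummer extensions of each prime degree. It follows that infinite superrosy NIP fields are algebraically closed or real closed. We also prove that the full conjecture is equivalent to the statement that every infinite NIP field is large. The last section answers a question of Kuhlmann on Kummer extensions with dependent defect.
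\end{abstract}

\maketitle

\section{Introduction}

By \cite{KSW}, an infinite NIP field has no Artin-Schreier extensions, and by \cite{CKS}, an infinite NTP$_2$ field has only finitely many. Kuhlmann deduced in \cite{Ku} that every nontrivial valuation on an NTP$_2$ field of positive characteristic is semitame, and he began to study the parallel question for Kummer extensions. In these results the valuation is given. The central problem of the subject is to show that there is a valuation in the first place:

\sn
{\bf Shelah's conjecture.} {\it Every infinite NIP field is separably closed, real closed, or admits a nontrivial henselian valuation.}

\smallskip
The conjecture implies that every NIP valued field is henselian \cite{HHJ}, and by \cite{AJ} it would lead to a classification of all NIP fields. Johnson proved it for fields of finite dp-rank \cite{J6}, and he proved that NIP valued fields of positive characteristic are henselian \cite{J1}. Large stable fields are separably closed by \cite{JTWY}; for recent work on stable fields, see \cite{CFTY}.

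Dupont, Hasson and S.~Kuhlmann \cite{DHK} proposed to obtain the valuation from the topology generated by the subgroup $K^{\times\ell}$ of $\ell$-th powers. The difficulty is to derive the axioms of a V-topology from NIP. Fields in which these subgroups have finite index were studied by Krupi\'nski \cite{Kr}. We settle the conjecture for such fields. The following will be proven in Section~\ref{sectpf}:

\begin{theorem}\label{MTfin}
Take an infinite NIP field $K$. Assume that every finite extension of $K$ has only finitely many Kummer extensions of degree $\ell$, for each prime $\ell\ne\chara K$. Then $K$ is separably closed, real closed, or admits a nontrivial definable henselian valuation. Moreover, every valuation $v$ for which $(K,v)$ is NIP is henselian.
\end{theorem}

A profinite group is \textbf{small} if it has only finitely many open subgroups of each index. The second part of the next result was conjectured in the theory of rosy fields; see \cite{EKP,Kr}.

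\begin{corollary}\label{cor}
1) Shelah's conjecture holds for all fields with small absolute Galois group.
\sn
2) Every infinite superrosy NIP field is algebraically closed or real closed.
\end{corollary}

NIP fields can have infinitely many Kummer extensions of degree $\ell$. An example is $\mathbb C((\Gamma))$ with $\Gamma/\ell\Gamma$ infinite. For the general case, we reduce the conjecture to a statement about rational points. A field $K$ is \textbf{large} if every curve over $K$ with a smooth $K$-rational point has infinitely many $K$-rational points \cite{Po}. For a prime $\ell\ne\chara K$, consider the condition:

\sn
{\bf (R$_\ell$)} for every finite $C\subset K$ there is $x\in K^\times$ with $1+cx\in K^{\times\ell}$ for all $c\in C$.

\sn
Large fields satisfy (R$_\ell$), because the curve $Y_c^\ell=1+cX$, $c\in C$, has the smooth point $(0,1,\ldots,1)$.

\begin{theorem}\label{MTlarge}
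Let $p$ be a prime or $0$. The following are equivalent:
\sn
a) Shelah's conjecture holds for all fields of characteristic $p$,
\sn
b) every infinite NIP field of characteristic $p$ is large,
\sn
c) every infinite NIP field of characteristic $p$ satisfies {\rm (R$_\ell$)} for all primes $\ell\neq p$.
\end{theorem}

Both theorems rest on a construction of field topologies that uses no rank or dimension. Call a subgroup $T$ of $K^\times$ \textbf{rich} if for every finite $C\subset K$ the set
\[
U_C\>:=\>\{x\mid 1+cx\in T\mbox{ for all }c\in C\}
\]
contains a nonzero element. Thus (R$_\ell$) says that $K^{\times \ell}$ is rich. Subgroups of finite index are always rich. In Section~\ref{secttop} we will prove:

\begin{theorem}\label{MTtop}
Take an infinite NIP field $K$, possibly with additional structure, and a proper definable rich subgroup $T$ of $K^\times$. Then for a suitable finite $C\subset K$, the sets $cU_C$, $c\in K^\times$, form a basis of neighborhoods of $0$ for a non-discrete, Hausdorff, locally bounded field topology in which $T$ is open.
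\end{theorem}

In Sections~\ref{sectfin} and~\ref{sectinf} we show that, under the hypotheses of our main theorems, this topology comes from finitely many valuations on an elementary extension.

We do not prove Shelah's conjecture in full. Also, Theorem~\ref{MTlarge} is a statement about the class of all NIP fields: to treat one field $K$, the proof uses (R$_\ell$) for auxiliary fields as well. This leaves the following

\sn
{\bf Open questions:} Does every infinite NIP field satisfy (R$_\ell$)? Does largeness of $K$ alone suffice for Shelah's conjecture to hold for $K$?

\smallskip
Section~\ref{sectdef} is independent of the others. It gives a positive answer to the question in \cite{Ku} whether one Kummer extension with dependent defect forces infinitely many.

Our references for NIP theories and for valuation theory are \cite{Si} and \cite{EP}.

\section{Preliminaries}

\subsection{NIP fields}\label{sectNIP}
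Fields may carry additional structure, and ``definable'' means definable with parameters. A structure is \textbf{NIP} if no uniformly definable family of sets shatters arbitrarily large finite sets. This property is preserved under elementary equivalence and interpretations.

A subset of $M^d$ is \textbf{externally definable} if it is the trace of a set definable in an elementary extension of $M$. By compactness, the intersection of a downward directed family of uniformly definable sets is externally definable. We write $M\Sh$ for the expansion of $M$ by all externally definable sets. We will use the following known results.

\sn
{\bf (F1)} If $M$ is NIP, then so is $M\Sh$ (Shelah; see \cite[Chapter 3]{Si}).

\sn
{\bf (F2)} For every uniformly definable family of subgroups of an abelian group in an NIP structure, there is $n\ge1$ with the following property. There are no members $H_0,\ldots,H_n$ and elements $x_0,\ldots,x_n$ such that $x_j\in H_i\Leftrightarrow i\ne j$. This is the Baldwin--Saxl lemma; see \cite[Chapter 2]{Si}.

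\sn
{\bf (F3)} An infinite NIP field of characteristic $p>0$ has no Galois extension of degree $p$ \cite{KSW}.

\sn
{\bf (F4)} An NIP valued field of positive characteristic is henselian \cite{J1}.

\sn
{\bf (F5)} Take a field $F$ that contains $\sqrt{-1}$ and a primitive $\ell$-th root of unity, with $F^{\times\ell}\ne F^\times$. Assume that $F$ has a nontrivial valuation of residue characteristic $\ne\ell$ whose $1$-units are $\ell$-th powers. Then $F$ has a nontrivial valuation that is definable in the language of rings without parameters. Indeed, the given valuation is $\ell$-henselian \cite[Section 4.2]{EP}. So the canonical $\ell$-henselian valuation is nontrivial, and it is definable by the main theorem of \cite{JK}.

\subsection{Rich sets}
Take an infinite field $K$. We call a set $X\subseteq K^d$ \textbf{rich} if for every finite $P\subset K^d$ there are $a\in K^d$ and $b\in K^\times$ with $a+bP\subseteq X$. For subgroups of $K^\times$ this agrees with the earlier definition: take $P=C\cup\{0\}$ and $x=b/a$. A rich set contains an affine basis, so no nonzero affine form with coefficients in an extension of $K$ vanishes on it.

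The next lemma is a form of Gallai's theorem. Arguments of this kind were applied to multiplicative subgroups in \cite{BS,Tu}.

\begin{lemma}\label{gallai}
If a finite union of subsets of $K^d$ is rich, then one of them is rich. In particular, a subgroup of finite index in a rich subgroup of $K^\times$ is rich.
\end{lemma}
\begin{proof}
Suppose that $X_1\cup X_2$ is rich but $X_1$ and $X_2$ are not. Then there is a finite $P$ such that neither of them contains a set $a+bP$ with $b\neq0$. By the Hales--Jewett theorem \cite{HJ}, there is $m$ such that every $2$-coloring of $P^m$ has a monochromatic combinatorial line. Choose $b_1,\ldots,b_m\in K$ such that all nonempty subsums are nonzero. There are $a$ and $b\ne0$ with $a+b\sum_i b_iP\subseteq X_1\cup X_2$. Color $(x_1,\ldots,x_m)\in P^m$ according to whether $a+b\sum_i b_ix_i$ lies in $X_1$. A monochromatic line contradicts the choice of $P$.
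\end{proof}

\subsection{Definable subrings}
Part 1) of the following lemma is known; see \cite{dEH,J7}.

\begin{lemma}\label{rings}
Take a definable subring $S$ of an NIP field, and take $n$ as in {\rm (F2)} for the family of its principal ideals.
\sn
1) $S$ has no $n+1$ pairwise incomparable prime ideals. Hence $S$ has finitely many maximal ideals, and they are definable. If $\fP$ is a minimal prime over a radical ideal $\fa$, then $\fP=\{x\in S\mid s_0x\in\fa\}$ for some $s_0\in S\setminus\fP$.
\sn
2) Take a subfield $K$ of $S$ and $s,t\in S$. Then $t^n\in(s-ct)S$ for all but at most $n$ elements $c\in K$. If $K$ is infinite, then any finitely many elements of $S$ lie in the radical of $uS$ for some $K$-linear combination $u$ of them.
\end{lemma}
\begin{proof}
1): Suppose that $\fp_0,\ldots,\fp_n$ are pairwise incomparable. By prime avoidance, there are $a_i\in\fp_i\setminus\bigcup_{j\ne i}\fp_j$. Then $H_i=a_iS$ and $x_j=\prod_{i\ne j}a_i$ contradict (F2). So $\fa$ is the intersection of finitely many minimal primes, and we take $s_0\notin\fP$ in the intersection of those different from $\fP$. Applying this to the Jacobson radical $\Jac S$, which is definable, shows that the maximal ideals are definable.
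\sn
2): If $c_0,\ldots,c_n$ were exceptions, then $H_i=(s-c_it)S$ and $x_j=\prod_{i\ne j}(s-c_it)$ would contradict (F2), since $x_j\equiv t^n\prod_{i\ne j}(c_j-c_i)$ modulo $H_j$. If $c$ is no exception, then both $s$ and $t$ lie in the radical of $(s-ct)S$. The last assertion follows by induction.
\end{proof}

\subsection{A criterion for valuation rings}
Take a field extension $F|K$ and $y\in F\setminus K$. A \textbf{M\"obius transform} of $y$ is an element $(\alpha y+\beta)/(\gamma y+\delta)$ with $\alpha,\beta,\gamma,\delta\in K$ and $\alpha\delta\ne\beta\gamma$. The following is a variant of a criterion used by Johnson in \cite{J3}.

\begin{lemma}\label{moeb}
Take a ring $S$ with $K\subseteq S\subseteq F$, and a maximal ideal $\fM$ of $S$. If some M\"obius transform of $y$ lies in $S$, then $y\in S_\fM$ or $1/y\in\fM S_\fM$. If this holds for every $y\in F\setminus K$, then $S_\fM$ is a valuation ring of $F$.
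\end{lemma}
\begin{proof}
Write $y=(\alpha u+\beta)/(\gamma u+\delta)$ with $u\in S$ and $\alpha\delta\ne\beta\gamma$. Numerator and denominator generate the unit ideal, so they do not both lie in $\fM$.
\end{proof}

\section{The topology of a rich subgroup}\label{secttop}
Throughout this section, $K$ is an infinite NIP field and $T$ is a proper definable rich subgroup of $K^\times$. We fix a $|K|^+$-saturated elementary extension $\KK$ of $K$. From now on, $T$ and $U_C$ denote the corresponding subsets of $\KK$. We set
\[
I\>:=\>\{\epsilon\in\KK\mid 1+K\epsilon\subseteq T\}\>,\qquad R\>:=\>\{y\in\KK\mid yI\subseteq I\}\>.
\]
So $I$ is the intersection of the sets $U_C$ for finite $C\subset K$. Clearly $KI\subseteq I$ and $I\cap K=\{0\}$. Richness of $T$ passes to $\KK$, so saturation gives:
\begin{equation}\label{absorb}
\mbox{for every $y\in\KK$ there is $\epsilon\ne0$ with $\epsilon\in I$ and $\epsilon y\in I$.}
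\end{equation}
Since $1+c\epsilon/(1+\epsilon)=(1+(c+1)\epsilon)/(1+\epsilon)$, we also have
\begin{equation}\label{inverse}
(1+I)^{-1}\>=\>1+I\>.
\end{equation}
Our main task is to show that $I$ is closed under sums and products.

\subsection{A basic lemma}
The following lemma is modeled on Johnson's argument that infinitesimals cannot displace definable sets \cite{J1}. Richness takes the place of the rank used there.

\begin{lemma}\label{slide}
Take $\epsilon\in I$ and an affine self-map $\eta$ of $\KK^d$ with coefficients in $K$ such that $h=\mathrm{id}+\epsilon\eta$ is invertible. Take any affine form $\lambda$ on $\KK^d$. Then the set of all $x\in K^d$ for which exactly one of $\lambda(x)$ and $\lambda(hx)$ lies in $T$ is not rich.
\end{lemma}
\begin{proof}
Suppose that it is rich. Then $\lambda\ne0$. We remove the zeros of $\lambda$ and $\lambda\circ h$ from it, and by Lemma~\ref{gallai} a rich set $D$ remains.

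By induction on $m$, we construct affine forms $\lambda_1,\ldots,\lambda_m$ over $K$ and a finite set $P\subset K^d$ with two properties: no $\lambda_j$ has a zero in $P$, and every subset of $\{1,\ldots,m\}$ equals $\{j\mid\lambda_j(x)\in T\}$ for some $x\in P$. This will contradict NIP. For $m=0$, take a single point.

Given the data for $m$, choose a map $\sigma(x)=a+bx$ over $K$ with $b\ne0$ and $\sigma P\subseteq D$. For $x\in P$, set
\[
x'\>:=\>\sigma^{-1}h\sigma x\>=\>x+\epsilon b^{-1}\eta(\sigma x)\>.
\]
For $j\le m$ we have $\lambda_j(x')\in\lambda_j(x)(1+K\epsilon)\subseteq\lambda_j(x)T$. The form $\lambda_{m+1}:=\lambda\circ\sigma$ is nonzero at $x$ and at $x'$, and it sends exactly one of them into $T$. Hence $\lambda_1,\ldots,\lambda_{m+1}$ and $P\cup\{x'\mid x\in P\}$ have the two properties in $\KK$. As $K\prec\KK$, such data also exist in $K$.
\end{proof}

\subsection{Proof of Theorem~\ref{MTtop}}
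Lemma~\ref{slide} only gives information outside of an exceptional set. To remove the exceptions, we apply it to elementary matrices and then use that these generate diagonal matrices.

\begin{proposition}\label{ring}
1) $R$ is a ring with $K\subseteq R\ne\KK$ and with quotient field $\KK$. The set $I$ is a nonzero ideal of $R$, and $1+I\subseteq R^\times\cap T$.
\sn
2) There is a finite $C\subset K$ with $1\in C$ such that for $U=U_C$,
\[
R\>=\>\bigcup_{c\in K^\times}cU\quad\mbox{ and }\quad I\>=\>\bigcap_{c\in K^\times}cU\>.
\]
The sets $cU$ are downward directed. Hence $I$ and $R$ are definable in $\KK\Sh$.
\sn
3) If $y\in\KK$ and $yI\subseteq R$, then $y\in R$.
\end{proposition}
\begin{proof}
The set $(T\cap K)\times K^2$ is rich. By Lemma~\ref{gallai}, it belongs to an ultrafilter $q$ on $K^3$ all of whose members are rich. Let $\Lambda$ be the set of all linear forms $\lambda$ on $\KK^3$ with $\{x\in K^3\mid\lambda(x)\in T\}\in q$. If $x^*$ realizes the limit type of $q$ over $\KK$, then $\Lambda=\{\lambda\mid\lambda(x^*)\in T\}$. So $\Lambda$ is externally definable, and the group
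\[
N\>:=\>\{g\in\mathrm{GL}_3(\KK)\mid\Lambda\circ g=\Lambda\}
\]
is definable in $\KK\Sh$. Write $e_{ij}(a)$ for the elementary matrices and set
\[
J\>:=\>\{a\in\KK\mid e_{ij}(a)\in N\mbox{ for all }i\ne j\}\>.
\]
This is an additive group. It is closed under multiplication since $[e_{ik}(a),e_{kj}(b)]=e_{ij}(ab)$ for distinct $i,j,k$. By Lemma~\ref{slide}, it contains $I$. Thus $J$ is an ideal of the ring $S:=\{y\in\KK\mid yJ\subseteq J\}$. This ring is definable in $\KK\Sh$, and by (\ref{absorb}) its quotient field is $\KK$.

We claim:
\begin{equation}\label{unit}
\mbox{if $a,b\in J$ and $u=1+ab\in S^\times$, then $u\in T$.}
\end{equation}
Indeed, $a/u$ and $b/u$ lie in $J$, so
\[
\mathrm{diag}(u,u^{-1},1)\>=\>e_{21}(-b/u)\,e_{12}(a)\,e_{21}(b)\,e_{12}(-a/u)\>\in\>N\>.
\]
The form $x_1$ lies in $\Lambda$, hence so does $ux_1$. Therefore some $x\in K^3$ satisfies both $x_1\in T$ and $ux_1\in T$. This proves (\ref{unit}).

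If $S$ were a field, then $J=S=\KK$, and (\ref{unit}) would give $T=\KK^\times$. So the maximal ideals of $S$ are nonzero. By (F1) and Lemma~\ref{rings}, there are only finitely many. Hence there is a nonzero $a\in J\cap\Jac S$, and (\ref{unit}) yields $1+aJ\subseteq T$.

Sums and products of elements of $I$ lie in $J$. So by saturation there is a finite $C\subset K$ with $1\in C$ such that $U=U_C$ satisfies
\begin{equation}\label{unif}
1+a(x+y)\in T\quad\mbox{and}\quad1+axy\in T\qquad\mbox{for all }x,y\in U\>.
\end{equation}
Since $K\prec\KK$, we can replace $a$ in (\ref{unif}) by an element of $K^\times$. As $KI\subseteq I\subseteq U$, it follows that $I+I\subseteq I$ and $UI\subseteq I$. Hence $R$ is a ring that contains $\bigcup_{c\in K^\times}cU$, and $I$ is a proper ideal of $R$. Together with (\ref{absorb}) and (\ref{inverse}), this proves 1).

Suppose that $yI\subseteq\bigcup_{c\in K^\times}cU$. By saturation, the same inclusion holds with some $U_{C'}$ in place of $I$. Since $U_{C'}$ contains an element of $K^\times$, we obtain $y\in\bigcup_{c\in K^\times}cU$. This proves the formula for $R$, and also 3).

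The formula for $I$ holds because $1\in C$. Given $c_1,\ldots,c_m\in K^\times$, every nonzero $\epsilon\in I$ satisfies $\epsilon U\subseteq I\subseteq\bigcap_i c_iU$. Since $K\prec\KK$, there is $c\in K^\times$ with $cU\subseteq\bigcap_i c_iU$. This completes the proof of 2).
\end{proof}

Theorem~\ref{MTtop} now follows. The sets $cU$ form a filter basis with intersection $I$. By saturation, the inclusions
\[
I\pm I\subseteq I\>,\quad KI\subseteq I\>,\quad I\cdot I\subseteq I\>,\quad(1+I)^{-1}\subseteq1+I
\]
translate into the axioms of a field topology for the sets $cU\cap K$. The topology is non-discrete since $I\ne\{0\}$, Hausdorff since $I\cap K=\{0\}$, and locally bounded since $UI\subseteq I$. The group $T$ is open since $1+U\subseteq T$.

\section{The case of finite index}\label{sectfin}
For the proof of henselianity, we need to treat subgroups of finite index in open subgroups too.

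\begin{proposition}\label{finite}
Take an infinite NIP field $K$ and a definable subgroup $G$ of $K^\times$. Assume that $G=K^\times$, or that $G$ is open in the topology generated by nontrivial definable valuations $v_1,\ldots,v_r$. Take a definable subgroup $T\ne K^\times$ of finite index in $G$. Then $T$ is rich, and the ring $R$ of Section~\ref{secttop} is the intersection of finitely many nontrivial valuation rings of $\KK$, each of which is definable in $\KK\Sh$.
\end{proposition}
\begin{proof}
If $G=K^\times$, set $W=K^\times$. Otherwise, let $\cO$ be the intersection of the valuation rings of $v_1,\ldots,v_r$ on $\KK$, choose $d\in K^\times$ with $1+d\cO\subseteq G$, and set $W=(1+d\cO)\cap K$. In both cases $W$ is a rich subset of $G$. So $T$ is rich by Lemma~\ref{gallai}.

Take $y\in\KK\setminus K$. We first find a M\"obius transform $y'$ of $y$ with $W+y'\subseteq G$. If $G=K^\times$, take $y'=y$. Otherwise choose distinct $c_0,\ldots,c_r\in K$. For each $i$, at most one $j$ satisfies $v_i(y-c_j)>\max_{k\ne k'}v_i(c_k-c_{k'})$. Hence there are $j$ and $b\in K^\times$ such that $y':=b/(y-c_j)\in d\cO$, as required.

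Take $C$ and $U$ from Proposition~\ref{ring}, and take $\epsilon\in I$. We apply Lemma~\ref{slide} to the maps $h(x)=x+c\epsilon$ and the forms $\lambda(x)=(x+y')/g$, where $c\in C$ and $g$ runs through representatives of the finite group $G/T$. By Lemma~\ref{gallai}, the exceptional sets do not cover $W$. So there is $x\in W$ with $x+y'+c\epsilon\in(x+y')T$ for all $c\in C$. That is, $\epsilon\in(x+y')U$.

By saturation, finitely many $x\in W$ suffice for all $\epsilon\in I$. Thus the $K$-vector space $I$ is a finite union of subspaces $I\cap(x+y')R$. As $K$ is infinite, one of them equals $I$. For this $x$, part 3) of Proposition~\ref{ring} gives $1/(x+y')\in R$.

By Lemma~\ref{moeb}, the localizations of $R$ at its maximal ideals are valuation rings. They are nontrivial since $R$ is not a field. By Lemma~\ref{rings}, there are finitely many, and they are definable in $\KK\Sh$.
\end{proof}

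\section{The case of infinite index}\label{sectinf}
Throughout this section, $K$ is an infinite NIP field that satisfies (R$_\ell$) for a prime $\ell\ne\chara K$, and $T=K^{\times\ell}\ne K^\times$. We keep the notation $\KK$, $I$, $R$, $C$, $U$ of Section~\ref{secttop}. We fix $n$ as in (F2) for the family of all groups $yR$, $y\in\KK$, in $\KK\Sh$.

\begin{lemma}\label{semi}
If $y\in\KK$ and $y^k\in I$ for all sufficiently large $k$, then $y\in I$.
\end{lemma}
\begin{proof}
Suppose not. After replacing $y$ by its last power that does not lie in $I$, we have $y^2K[y]\subseteq I$. For every $c\in K$,
\[
(1+cy)(1-cy/\ell)^\ell\>\in\>1+y^2K[y]\>\subseteq\>T\>.
\]
Hence $1+cy\in T$. So $y\in I$, a contradiction.
\end{proof}

\subsection{The rings $O_t$}
Take a nonzero $t\in I$ and set $A=R[1/t]$. For $y\in A$, define
\[
o(y)\>:=\>\sup\{m\in\Z\mid y\in t^mR\}\>,\qquad\nu(y)\>:=\>\lim_{k\to\infty}\frac{o(y^k)}{k}\>\in\>\R\cup\{\infty\}\>.
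\]
This is the usual passage from a non-archimedean seminorm to its spectral seminorm, written additively \cite[Section 1.3.2]{BGR}. The limit exists, $\nu\ge o$, and
\begin{gather*}
\nu(x+y)\ge\min\{\nu(x),\nu(y)\}\>,\qquad\nu(xy)\ge\nu(x)+\nu(y)\>,\\
\nu(ct^my^k)=m+k\nu(y)\qquad\mbox{for }c\in K^\times,\ m\in\Z,\ k\ge1\>.
\end{gather*}
Hence
\[
O_t\>:=\>\{y\in A\mid\nu(y)\ge0\}
\]
is a ring that contains $R$, and $M_t:=\{y\in A\mid\nu(y)>0\}$ is an ideal of $O_t$. If $y\in M_t$, then $y^k\in tR\subseteq I$ for all large $k$. So $M_t\subseteq I$ by Lemma~\ref{semi}. Further, for $y\in\KK$,
\begin{equation}\label{cic}
\mbox{if $ty^k\in O_t$ for all $k\ge1$, then $y\in O_t$.}
\end{equation}

\begin{lemma}\label{scale}
1) Take $y\in A$. For all but at most $2n$ elements $c\in K$, we have $y\ne c$ and $1/(y-c)\in O_t$.
\sn
2) $O_t$ has only finitely many maximal ideals, and their intersection is $M_t$.
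\end{lemma}
\begin{proof}
1): Write $y=s/t^m$ with $s\in R$ and $m\ge0$. By part 2) of Lemma~\ref{rings}, $y-c\in A^\times$ for all but at most $n$ elements $c$. Suppose that among the remaining ones there are distinct $c_0,\ldots,c_n$ such that $z_i:=1/(y-c_i)$ satisfies $\nu(z_i)=-\alpha_i<0$. For $i\ne j$ we have $z_iz_j=(z_i-z_j)/(c_i-c_j)$, so
\[
\nu(z_iz_j)\>\ge\>-\max\{\alpha_i,\alpha_j\}\>.
\]
Set $\alpha=\min_i\alpha_i$ and choose rational numbers $\beta_i$ with $\alpha_i-\alpha/2<\beta_i<\alpha_i$. For $k\ge1$ such that all $k\beta_i$ are integers, set $f_i=t^{k\beta_i}z_i^k$. Then $\nu(f_i^2)<0$, so $f_i^2\notin R$. For $i\ne j$, the quotient $o(f_if_j)/k$ tends to $\beta_i+\beta_j+\nu(z_iz_j)>0$. So for large $k$ we have $f_j\in f_i^{-1}R\Leftrightarrow i\ne j$. This contradicts the choice of $n$.

\sn
2): Suppose that there are $2n+1$ maximal ideals. By the Chinese remainder theorem, some $y\in O_t$ is congruent to $2n+1$ distinct elements of $K$ modulo these ideals, contrary to 1).

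Let $\fM_1,\ldots,\fM_r$ be the maximal ideals. For each $i$, choose a valuation $w_i$ of $\KK$ whose ring dominates $(O_t)_{\fM_i}$. By 1) and Lemma~\ref{moeb}, every $y\in A$ with $w_iy\ge0$ lies in $(O_t)_{\fM_i}$. Hence
\[
O_t\>=\>\{y\in A\mid w_iy\ge0\mbox{ for all }i\}\>.
\]
Since $1+M_t\subseteq1+I\subseteq R^\times$, we have $M_t\subseteq\Jac O_t$.

Conversely, take a nonzero $z\in\Jac O_t$. Then $w_iz>0$ for all $i$. Call $i$ bad if $kw_iz<w_it$ for all $k\ge1$. Choose $m\ge1$ such that $mw_iz>w_it$ for all $i$ that are not bad. By 1), applied to $z^{m+1}/t$, there is $c\in K^\times$ such that
\[
y\>:=\>\frac{z^m}{z^{m+1}-ct}\>\in\>A\>.
\]
If $i$ is not bad, then $w_iy=mw_iz-w_it>0$. If $i$ is bad, then $w_iy=-w_iz<0$, but $w_i(ty^k)>0$ for all $k$. So $y\in O_t$ by (\ref{cic}), which shows that no $i$ is bad. Therefore $z^m/t\in O_t$, and $z\in M_t$.
\end{proof}

\subsection{Construction of the valuations}

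\begin{proposition}\label{infinite}
Assume that every infinite NIP field of the same characteristic as $K$ satisfies {\rm (R$_\ell$)}. Then $R$ is the intersection of finitely many nontrivial valuation rings of $\KK$, each of which is definable in $\KK\Sh$.
\end{proposition}
\begin{proof}
Take $y\in\KK\setminus K$, and set $y_c=1/(y-c)$ for $c\in K$. As at the end of the proof of Proposition~\ref{finite}, it suffices to show that some $y_c$ lies in $R$.

\sn
{\it Step 1: the ideal of denominators.} The set $\fa_c:=\{t\in I\mid ty_c\in I\}$ is an ideal of $R$, and it is nonzero by (\ref{absorb}). Take $b\in K$ and a nonzero $t\in\fa_b$. Then $y_b\in R[1/t]$. For $c\ne b$ we have
\[
\Bigl(y_b-\frac1{c-b}\Bigr)^{-1}\>=\>-(c-b)-(c-b)^2y_c\>.
\]
So by Lemma~\ref{scale}, $y_c\in O_t$ for all but at most $2n$ elements $c$. For these, $ty_c\in M_t\subseteq I$, that is, $t\in\fa_c$.

It follows that $\fa:=\bigcup_{c\in K}\fa_c$ is an ideal, and that it is the union of the $\fa_c$ for any $2n+1$ values of $c$. A vector space over an infinite field is not a finite union of proper subspaces. Hence $\fa_c=\fa$ for all but at most $2n$ values of $c$. Fix two such values $b\ne b'$, and set $z=y_b$. If $\fa=I$, then $z\in R$ and we are done. So suppose that $\fa\ne I$.

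\sn
{\it Step 2: an auxiliary NIP field.} The ring $O:=\{x\in\KK\mid x\fa\subseteq\fa\}$ contains $R$ and is definable in $\KK\Sh$. It contains $z$, since for $t\in\fa$ we have $tz\in I$ and
\[
tz\,y_{b'}\>=\>\frac{ty_b-ty_{b'}}{b-b'}\>\in\>I\>.
\]
By (\ref{cic}), $O\subseteq O_t$ for every nonzero $t\in\fa$.

The ideal $\fa$ of $O$ is radical. Indeed, if $x\in O$ has a power in $\fa$, then all large powers of $x$ and of $xz$ lie in $\fa\subseteq I$. So $x\in I$ and $xz\in I$ by Lemma~\ref{semi}.

Hence there is a minimal prime $\fP$ of $O$ over $\fa$ with $I\not\subseteq\fP$. By Lemma~\ref{rings}, $\fP$ is definable in $\KK\Sh$, and there is $s_0\in O\setminus\fP$ with $s_0\fP\subseteq\fa$. The quotient field of $O/\fP$ is NIP and contains $K$. By assumption, it satisfies (R$_\ell$). We apply this to the image of $C':=C\cup Cz$ and clear denominators. This gives $s,e,b_c\in O\setminus\fP$ such that
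\[
\pi_c\>:=\>s^\ell+ces^{\ell-1}-b_c^\ell\>\in\>\fP\qquad\mbox{for all }c\in C'\>.
\]

\sn
{\it Step 3: lifting the solution.} Apply part 2) of Lemma~\ref{rings} to the elements $s_0\pi_c\in\fa$ together with one nonzero element of $\fa$. We obtain a nonzero $t\in\fa$ such that each $s_0\pi_c$ has a power in $tR$, and therefore lies in $M_t$.

Since $\fa$ is radical and contains $tR$, we have $M_t\cap O\subseteq\fa\subseteq\fP$. By part 2) of Lemma~\ref{scale}, some maximal ideal $\fM$ of $O_t$ satisfies $\fM\cap O\subseteq\fP$. Then $s,s_0,b_c\notin\fM$, and hence $\pi_c\in\fM$.

By the Chinese remainder theorem, there is $\epsilon\in O_t$ which satisfies $s\epsilon\equiv e$ modulo $\fM$ and lies in all other maximal ideals. For $c\in C'$, the element $1+c\epsilon$ is then a nonzero $\ell$-th power modulo every maximal ideal of $O_t$. So it lies in $O_t^{\times\ell}(1+M_t)\subseteq T$. This means that $\epsilon$ and $\epsilon z$ lie in $U\subseteq R$.

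Consequently, $\epsilon\in O$ and $\epsilon I\subseteq\fa\subseteq\fP$. As $I\not\subseteq\fP$, we get $\epsilon\in\fP$. But also $s\epsilon-e\in\fM\cap O\subseteq\fP$. So $e\in\fP$, a contradiction.
\end{proof}

\section{Henselian valuations}\label{sectpf}

\subsection{Uniqueness of the topology}
For two valuation rings $\cO_1,\cO_2$ of a field, the set $\cO_1\cO_2$ of all products is their finest common coarsening. They are \textbf{independent} if this is the whole field. For definable valuations, independence is therefore preserved in elementary extensions.

\begin{lemma}\label{two}
Take an NIP field $K$ that contains a primitive $\ell$-th root of unity $\zeta$. Assume that $K^{\times\ell}$ has finite index in $K^\times$, or that it is open in the topology generated by finitely many nontrivial definable valuations. Then no two nontrivial definable valuations of $K$ are independent.
\end{lemma}
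\begin{proof}
Suppose that $v_1$ and $v_2$ are independent. Set $\gamma_i=v_i(\zeta-1)\ge0$ and consider the groups
\begin{align*}
B&\>:=\>\{z\mid v_i(z-1)>\gamma_i\mbox{ for }i=1,2\}\>,\\
B'&\>:=\>\{x\mid v_i(x-1)>\ell\gamma_i\mbox{ for }i=1,2\}\>.
\end{align*}
We have $z^\ell-1=\prod_j(z-\zeta^j)$, and differences of distinct $\ell$-th roots of unity have value $\gamma_i$ under $v_i$. So $z^\ell\in B'$ if and only if there are $\ell$-th roots of unity $\zeta_1,\zeta_2$ with $v_i(z-\zeta_i)>\gamma_i$ for $i=1,2$. These are unique, and $z\mapsto(\zeta_1,\zeta_2)$ is a homomorphism with kernel $B$. Hence $T:=B^\ell$ has finite index in $B'\cap K^{\times\ell}$.

Thus Proposition~\ref{finite} applies to $T$, with $G=B'$ in the first case and $G=B'\cap K^{\times\ell}$ in the second. In $\KK$, the group $T$ contains $1+\epsilon R$ for some $\epsilon\ne0$. So it is open in the topology generated by finitely many nontrivial valuations, among which we may include $v_1$ and $v_2$.

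By the approximation theorem \cite[Section 2.4]{EP}, we can find $z\in\KK$ arbitrarily close to $\zeta$ in the topology of $v_1$, and to $1$ in all other topologies induced by these valuations. Then $z^\ell\in T$, so $z\in\zeta^jB$ for some $j$. This forces $\zeta_1=\zeta_2$, whereas $(\zeta_1,\zeta_2)=(\zeta,1)$.
\end{proof}

\begin{proposition}\label{exist}
Take an infinite NIP field $K$ that contains $\sqrt{-1}$ and a primitive $\ell$-th root of unity, with $K^{\times\ell}\ne K^\times$. Assume that $K^\times/K^{\times\ell}$ is finite, or that all infinite NIP fields of the same characteristic satisfy {\rm (R$_\ell$)}. Then $K$ has a nontrivial valuation that is definable in the language of rings.
\end{proposition}
\begin{proof}
Take $T=K^{\times\ell}$. By Proposition~\ref{finite} or~\ref{infinite}, $R$ is a finite intersection of nontrivial valuation rings definable in $\KK\Sh$. The group $T\supseteq1+I$ is open in the topology they generate. By Lemma~\ref{two}, applied to $\KK\Sh$, they are pairwise dependent. So they have a common nontrivial coarsening $\cO$. Its maximal ideal $\mathcal M$ is contained in $R$.

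Take a nonzero $\epsilon\in I$. Then $\epsilon\mathcal M\subseteq I$ is a nonzero proper ideal of $\cO$. Its radical $\fp$ is a prime ideal of $\cO$, and $\fp\subseteq I$ by Lemma~\ref{semi}. The nontrivial valuation ring $\cO_\fp$ has maximal ideal $\fp$, so its $1$-units are $\ell$-th powers. It contains $K$, so its residue characteristic is not $\ell$. Now (F5) applies to $\KK$, and the conclusion passes to $K\prec\KK$.
\end{proof}

\begin{proposition}\label{hens}
Take an NIP valued field $(K,v)$ of characteristic $0$ and a prime $\ell$. Assume that every finite extension of $K$ has only finitely many Kummer extensions of degree $\ell$, or that all NIP fields of characteristic $0$ satisfy {\rm (R$_\ell$)}. Then $v$ is henselian.
\end{proposition}
\begin{proof}
We begin with the reduction used in \cite{J1}. Suppose that $v$ is not henselian. Then it has two incomparable extensions, with rings $\cO_1$ and $\cO_2$, to a finite extension $L$ that contains a primitive $\ell$-th root of unity. These rings are localizations, at maximal ideals, of the integral closure of the valuation ring of $v$ in $L$. The integral closure is definable by means of characteristic polynomials. So by Lemma~\ref{rings}, $(L,\cO_1,\cO_2)$ is interpretable in $(K,v)$. The residue field $k$ of $\cO:=\cO_1\cO_2$, with the two induced valuations, is therefore NIP. These valuations are nontrivial and independent.

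If $\chara k>0$, then both are henselian by (F4). So $k$ is separably closed by the theorem of F.~K.~Schmidt \cite[Section 4.4]{EP}. This contradicts Lemma~\ref{two}, applied with any prime different from $\chara k$.

So $\chara k=0$, and $k$ contains a primitive $\ell$-th root of unity. By Lemma~\ref{two}, $k^\times/k^{\times\ell}$ is infinite. This group is a quotient of $\cO^\times/\cO^{\times\ell}$, which embeds in $L^\times/L^{\times\ell}$. Under our first assumption, this is a contradiction. Under the second, Proposition~\ref{infinite} applies to $k$. It yields an elementary extension $\KK$ of $k$ in which $\KK^{\times\ell}$ is open for finitely many nontrivial valuations definable in $\KK\Sh$. Our two valuations remain independent on $\KK$, which contradicts Lemma~\ref{two} for $\KK\Sh$.
\end{proof}

\subsection{Proof of Theorems~\ref{MTfin} and~\ref{MTlarge}}
Separably closed, real closed and henselian fields are large \cite{Po}. So a) implies b) in Theorem~\ref{MTlarge}. We saw in the Introduction that b) implies c).

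Now take an infinite NIP field $K$. Assume that it satisfies the hypothesis of Theorem~\ref{MTfin}, or that c) holds for its characteristic. By Proposition~\ref{hens} and (F4), every valuation $v$ for which $(K,v)$ is NIP is henselian. It remains to find a nontrivial definable valuation when $K$ is neither separably closed nor real closed.

By the Artin-Schreier theorem, $K(\sqrt{-1})$ is then not separably closed. So some finite extension $L_0$ of $K(\sqrt{-1})$ has a cyclic extension of some prime degree $\ell$. By (F3), $\ell\ne\chara K$. Let $L$ be obtained from $L_0$ by adjoining a primitive $\ell$-th root of unity. As $[L:L_0]$ is prime to $\ell$, the field $L$ still has a cyclic extension of degree $\ell$, so $L^{\times\ell}\ne L^\times$. By Proposition~\ref{exist}, $L$ has a nontrivial definable valuation. Since $L|K$ is finite, its restriction to $K$ is nontrivial and definable in $K$. This proves both theorems.

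\smallskip
Part 1) of Corollary~\ref{cor} is a special case of Theorem~\ref{MTfin}. For part 2), we use two known properties of an infinite superrosy field $K$, for which we refer to \cite{Kr}. First, $L^{\times m}$ has finite index in $L^\times$ for every finite extension $L$ and every $m\ge1$. Second, $K$ has no nontrivial definable valuation. By Theorem~\ref{MTfin}, $K$ is separably closed or real closed. It is also perfect, because the multiplicative group of a proper subfield of an infinite field has infinite index.

\section{Answering a question in \cite{Ku}}\label{sectdef}
Take a valued field $(K,v)$ of mixed characteristic $(0,p)$ and rank $1$ that contains a primitive $p$-th root of unity. We extend $v$ to the algebraic closure, with values in $\R$, and write $v(a-K)=\{v(a-c)\mid c\in K\}$.

We recall three facts from \cite[Sections 1 and 2]{Ku}. A Kummer defect extension of degree $p$ has a generator $\eta$ which is a $1$-unit with $\eta^p\in K$; the set $v(\eta-K)$ has no largest element and does not depend on the choice of such a generator. The defect is \textbf{dependent} if and only if $\sup v(\eta-K)<vp/(p-1)$. Conversely, a normal extension $K(a)|K$ of degree $p$ is a defect extension if $v(a-K)$ is bounded and has no largest element.

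In \cite[Theorem 1.4]{Ku}, the following is proven for extensions with $\sup v(\eta-K)<vp/p$, and the general case is posed as a question.

\begin{proposition}
If $(K,v)$ admits a Kummer extension of degree $p$ with dependent defect, then it admits infinitely many.
\end{proposition}
\begin{proof}
Take a generator $\eta$ as above and set $\delta=\sup v(\eta-K)$. Then $0<\delta<vp/(p-1)$. As the supremum is not attained, $vK$ is dense in $\R$. Choose a real number $\varepsilon$ with
\[
0<\varepsilon<\delta/2\quad\mbox{ and }\quad vp+\delta-(p+1)\varepsilon>p\delta\>.
\]
After dividing $\eta$ by a sufficiently good approximation from $K$, we may assume that $\xi:=\eta-1$ satisfies $v\xi>\delta-\varepsilon$. Set $b=\eta^p-1\in K$. Then $v(b-\xi^p)\ge vp+v\xi$.

Take $d\in K$ with $-\varepsilon<vd<0$. Then $v(d\xi)>0$, and
\[
(1+d\xi)^p-(1+d^pb)\>=\>\sum_{i=1}^{p-1}\binom pi(d\xi)^i+d^p(\xi^p-b)
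\]
has value at least $vp+v\xi+pvd>p\delta$. So some $p$-th root $\eta_d$ of $1+d^pb$ satisfies $v(1+d\xi-\eta_d)>\delta$. In particular, $\eta_d$ is a $1$-unit. All elements of $v(1+d\xi-K)=v(\eta-K)+vd$ are smaller than $\delta$, and therefore
\[
v(\eta_d-K)\>=\>v(\eta-K)+vd\>.
\]
This set has no largest element, and its supremum is $\delta+vd$. Hence $K(\eta_d)|K$ is a Kummer extension of degree $p$ with dependent defect, and the infinitely many possible values $vd$ give distinct extensions.
\end{proof}

\end{document}
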